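\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfc{{\mathbf c}} \def\bfx{{\mathbf x}} \def\bfxi{{\boldsymbol \xi}}
\def\calC{{\mathcal C}} \def\calH{{\mathcal H}} \def\calI{{\mathcal I}}
\def\calM{{\mathcal M}} \def\calP{{\mathcal P}} \def\calQ{{\mathcal Q}}
\def\dbC{{\mathbb C}} \def\dbF{{\mathbb F}} \def\dbN{{\mathbb N}}
\def\dbP{{\mathbb P}} \def\dbQ{{\mathbb Q}} \def\dbR{{\mathbb R}}
\def\dbZ{{\mathbb Z}}
\def\grB{{\mathfrak B}} \def\grE{{\mathfrak E}} \def\grL{{\mathfrak L}}
\def\grm{{\mathfrak m}} \def\grM{{\mathfrak M}}
\def\alp{\alpha} \def\bet{\beta} \def\gam{\gamma} \def\del{\delta}
\def\tet{\theta} \def\lam{\lambda} \def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\meas}{meas}

\begin{document}
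\title[The eighth moment of odd cubic Weyl sums]
{The eighth moment of odd cubic Weyl sums\\ for almost all leading coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eighth moment of the exponential sum of length $X$ with argument $\alp x^3+\bet x$ is
conjectured to be $O(X^4)$. We prove this bound after removing a set of $\alp$ of measure
$O(X^{-1/8})$. It follows that the conjecture holds for amplitudes up to $X^{17/32}$, and that
for almost all $\alp$ the sum is $O(X^{5/8+\eps})$ uniformly in $\bet$. We also raise the
exponent in Heath-Brown's form of Weyl's inequality from $\frac83 2^{-k}$ to $3\cdot 2^{-k}$.
\end{abstract}
\maketitle

\section{Introduction}
Write $e(z)=e^{2\pi iz}$, and for $X\ge 1$ put
$$g(\alp,\bet;X)=\sum_{1\le x\le X}e(\alp x^3+\bet x),\qquad
I_s(X)=\int_0^1\int_0^1|g(\alp,\bet;X)|^s\d\alp\d\bet .$$
One expects that $I_s(X)\ll X^{s/2}+X^{s-4}$ for every $s>0$. This is equivalent to the single
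estimate
\begin{equation}\label{1.1}
I_8(X)\ll X^4 .
\end{equation}
Hua's bounds \cite{Hua} for the sixth and tenth moments give $I_8(X)\ll X^{9/2+\eps}$. Using the
cubic case of Vinogradov's mean value theorem, Wooley \cite{Woo} proved that
\begin{equation}\label{1.2}
I_8(X)\ll X^{13/3+\eps}\quad\text{and}\quad I_9(X)\ll X^{5+\eps}.
\end{equation}
The corresponding problem with general coefficients originates in Bourgain's work \cite{Bou} on
the periodic KdV equation. It has been taken up by Hughes and Wooley \cite{HW}, Lai and Wu
\cite{LW} and Maldague \cite{Mal}, among others.

Our concern is with the inner integral
$$J(\alp;X)=\int_0^1|g(\alp,\bet;X)|^8\d\bet .$$
By H\"older's inequality, one has $J(\alp;X)\ge \lfloor X\rfloor^4$ for every $\alp$. Thus
(\ref{1.1}) says that, on average, $J(\alp;X)$ has the least possible order of magnitude. We show
that this is so outside a small set.

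\begin{theorem}\label{theorem1.1}
For each $X\ge 1$ there is a set $\grE\subseteq[0,1)$, of measure $O(X^{-1/8})$, for which
$$\int_{[0,1)\setminus\grE}\int_0^1|g(\alp,\bet;X)|^8\d\bet\d\alp\ll X^4 .$$
\end{theorem}

No factor $X^\eps$ is lost here, and no value of $\bet$ is discarded. The set $\grE$ is explicit,
and is defined without reference to $g$. It consists of the numbers $\alp$ having unusually few
rational approximations whose denominators are products of three primes of prescribed sizes. We
cannot show that the contribution of $\grE$ is also $O(X^4)$, so (\ref{1.1}) itself remains open.
However, that contribution is acceptable throughout a range of amplitudes.

\begin{theorem}\label{theorem1.2}
Let $\grL$ be the set of $(\alp,\bet)\in[0,1)^2$ with $|g(\alp,\bet;X)|\le X^{17/32}$. Then
$$\iint_{\grL}|g(\alp,\bet;X)|^8\d\alp\d\bet\ll X^4 .$$
\end{theorem}

The sixth moment gives such a bound only for amplitudes $O(X^{1/2})$. At the other end of the
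scale, amplitudes exceeding a large multiple of $X^{3/4}$ are known to contribute
$O(X^{4+\eps})$ (see \cite[Theorem 2]{Mal}, and compare \cite[Lemma 2.3]{Woo}). Our next result
limits the frequency with which $J(\alp;X)$ can be large.

\begin{theorem}\label{theorem1.3}
Uniformly for $Z\ge 1$, one has
\begin{equation}\label{1.3}
\meas\{\alp\in[0,1):J(\alp;X)>ZX^4\}\ll Z^{-1}+X^{-1/24}Z^{-2/3}.
\end{equation}
Consequently,
\begin{equation}\label{1.4}
\int_0^1\Bigl(\int_0^1|g(\alp,\bet;X)|^8\d\bet\Bigr)^{2/3}\d\alp\ll X^{8/3}.
\end{equation}
\end{theorem}

The estimate (\ref{1.4}) expresses square-root cancellation, and so has the correct order of
magnitude. In the two applications that follow, our results serve as a substitute for
(\ref{1.1}).

\begin{theorem}\label{theorem1.4}
For almost all real $\alp$, and for all $\eps>0$ and $X\ge 2$, one has
$$J(\alp;X)\ll_{\alp,\eps}X^4(\log X)^{1+\eps}$$
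and
$$\sup_{\bet\in\dbR}|g(\alp,\bet;X)|\ll_{\alp,\eps}X^{5/8}(\log X)^{1/8+\eps}.$$
\end{theorem}

In place of $5/8$, Weyl's inequality gives the exponent $3/4$, and the first bound of (\ref{1.2})
leads to $2/3$.

The second application concerns the sum $f_k(\alp;X)=\sum_{1\le x\le X}e(\alp x^k)$, and involves
no exceptional set.

\begin{theorem}\label{theorem1.5}
Fix $k\ge 6$. Let $\alp$ be real, let $a/q$ be a reduced fraction with $q\ge 1$ and
$|\alp-a/q|\le q^{-2}$, and put $\Theta=q^{-1}+X^{-3}+qX^{-k}$. Then
$$f_k(\alp;X)\ll X^{1+\eps}(X\Theta)^{\frac32 2^{-k}}.$$
\end{theorem}

Heath-Brown \cite[Theorem 1]{HB1} obtained this bound with $\frac43$ in place of $\frac32$. The
refinement in \cite[Theorem 1.3]{Woo} leaves his exponent unchanged in the central range
$X^3\le q\le X^{k-3}$. In this range we obtain $X^{1-3\cdot2^{-k}+\eps}$, which is what
Heath-Brown's method would deliver if (\ref{1.1}) were known. The case $k=6$ is the significant
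one, since for larger $k$ the exponent $1-1/(k(k-1))$ stemming from \cite{BDG} is superior. For
example, Theorem \ref{theorem1.5} and Roth's theorem show that
$f_6(\alp;X)\ll_{\alp,\eps} X^{61/64+\eps}$ for every real algebraic irrational $\alp$, where
\cite{HB1} gives the exponent $23/24$.

We now describe the method. Jutila's version of the circle method \cite{Jut} allows us to replace
most $\alp$ by fractions $a/q$ with $q=p_1p_2p_3$ a little larger than $X^{3/2}$. After Poisson
summation, the average of the eighth moment over $a$ is controlled by a sum of complete sums
$\lam_q(\bfc)$ that are multiplicative in $q$. Square-root cancellation in $\lam_q(\bfc)$ gives
nothing better than Hua's exponent $9/2$, so we need cancellation in the sum over $q$ as well. We
let $p_1$ and $p_2$ run over the same set of primes. The sum of
$\lam_{p_1}(\bfc)\lam_{p_2}(\bfc)$ is then a square, apart from its diagonal terms. We may
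therefore estimate $\lam_{p_3}(\bfc)$ pointwise while retaining all of the cancellation in $p_1$
and $p_2$. On reversing the Poisson summation, we arrive at the eighth moment of a shorter Weyl
sum. For this the imperfect bound (\ref{1.2}) suffices, because its loss is outweighed by the
saving in $\lam_{p_3}(\bfc)$.

Several of the ingredients have a history. Hooley \cite{Hoo} obtained cancellation over the
modulus in cubic problems by assuming a Riemann hypothesis for Hasse--Weil $L$-functions. Wang
\cite{Wan1} showed that a large sieve hypothesis may be used instead, and raised the possibility
of restricting to special moduli by Jutila's method. Heath-Brown \cite{HB3} exploited factorable
denominators in pointwise bounds for cubic Weyl sums. The return by Poisson summation to a sum of
the original type is reminiscent of his quadratic large sieve \cite{HB2}. Finally, in \S5 we
average over translates by multiples of $1/p$, a device used in a similar spirit by Lewko
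\cite{Lew} for polynomials with square frequencies.

A statement containing $\eps$ is asserted for every $\eps>0$. Implicit constants may depend on
$\eps$ and on the fixed exponents $k$, $\tet$, $\del$ and $\eta$. The letter $p$ always denotes a
prime, and a star on a sum over $a$ restricts it to reduced residues. We identify $[0,1)$ with
$\dbR/\dbZ$, and write $\|\alp\|$ for the distance from $\alp$ to the nearest integer. In proving
the theorems we may suppose that $X$ is large.

\section{Comparison of Weyl sums}
Fix an even, non-negative function $\psi\in C^\infty(\dbR)$, supported in $[-\frac18,\frac18]$ and
not identically zero, and put
$$\omega(t)=\int_\dbR\psi(u)e(ut)\d u .$$
Then $\omega$ is a real, even Schwartz function with Fourier transform $\psi$, and it is positive
on $[0,1]$. We shall work with the real-valued sum
$$G(\alp,\bet;Y)=\sum_{x\in\dbZ}\omega(x/Y)e(\alp x^3+\bet x).$$
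The integration over $\bet$ allows us to pass between $g$ and $G$, and to perturb $\alp$, at the
cost of a constant factor.

\begin{lemma}\label{lemma2.1}
Let $X\ge 1$ and $Y\ge 1$.
\begin{enumerate}
\item[(a)] If $\calI\subseteq[1,X]$ is an interval and $|\xi-\alp|\le X^{-3}$, then
$$\int_0^1\Bigl|\sum_{x\in\calI}e(\xi x^3+\bet x)\Bigr|^8\d\bet\ll J(\alp;X).$$
\item[(b)] If $Y\ge X$, then $J(\alp;X)\ll\int_0^1G(\alp,\bet;Y)^8\d\bet$.
\item[(c)] If $X\ge Y^{1+\eps}$, then $\int_0^1G(\alp,\bet;Y)^8\d\bet\ll J(\alp;X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of M. Riesz \cite[Chapter VII]{Zyg}, the operators that restrict a Fourier series to
an interval of frequencies are uniformly bounded on $L^8(\dbR/\dbZ)$. Suppose that the weights
$w_x$ are bounded, and have bounded total variation, on a finite interval $\calI$. Partial
summation then shows that
$$\int_0^1\Bigl|\sum_{x\in\calI}w_xa_xe(\bet x)\Bigr|^8\d\bet\ll
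\int_0^1\Bigl|\sum_{x\in\dbZ}a_xe(\bet x)\Bigr|^8\d\bet$$
whenever $\sum|a_x|<\infty$. For (a), take $w_x=e((\xi-\alp)x^3)$. For (b), take
$w_x=1/\omega(x/Y)$ and $\calI=[1,X]$. In (c), the terms of $G$ with $x=0$ or $|x|>X$ contribute
$O(1)$, which is acceptable since $J(\alp;X)\ge 1$. The terms with $1\le x\le X$ are treated by
taking $w_x=\omega(x/Y)$, and the remaining terms are their complex conjugates.
\end{proof}

\section{Products of complete cubic sums}
Let $q$ be squarefree and coprime to $6$. Define the real numbers
$$A(q,a,b)=q^{-1/2}\sum_{x=1}^qe\bigl((ax^3+bx)/q\bigr),$$
and for $\bfc\in\dbZ^8$ put
$$\lam_q(\bfc)=\frac1{q\varphi(q)}\sideset{}{^*}\sum_{a\bmod q}\ \sum_{b\bmod q}\
\prod_{i=1}^8A(q,a,b+c_i).$$
When $(q,r)=1$ one has $A(qr,a,b)=A(q,ar^2,b)A(r,aq^2,b)$. The Chinese Remainder Theorem
therefore gives
\begin{equation}\label{3.1}
\lam_{qr}(\bfc)=\lam_q(\bfc)\lam_r(\bfc).
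\end{equation}
Weil's bound shows that
\begin{equation}\label{3.2}
|A(p,a,b)|\le 2\qquad(p>3,\ p\nmid a),
\end{equation}
so that $\lam_p(\bfc)\ll1$ for every $\bfc$. For distinct shifts, cancellation in the sum over
$b$ alone can save a factor $p^{1/2}$ (see \cite{FKM} for results of this type). We need
square-root cancellation in both $a$ and $b$.

\begin{lemma}\label{lemma3.1}
If $p>3$ and $c_1,\ldots,c_8$ are distinct modulo $p$, then $\lam_p(\bfc)\ll p^{-1}$, with an
absolute implicit constant.
\end{lemma}

This is a statement about the subscheme $V_\bfc$ of $\dbP^7$ defined by
\begin{equation}\label{3.3}
\sum_{i=1}^8x_i^3=\sum_{i=1}^8x_i=\sum_{i=1}^8c_ix_i=0 .
\end{equation}
This cubic fourfold may be singular, but its singularities are too mild to disturb the point
count. See \cite{Wan2} for a general study of this phenomenon. We begin over the complex numbers.

\begin{lemma}\label{lemma3.2}
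Let $c_1,\ldots,c_8$ be distinct complex numbers. Then the Betti numbers of $V_\bfc(\dbC)$ satisfy
\begin{equation}\label{3.4}
b_5=b_7=0,\qquad b_6=b_8=1,\qquad b_i=0\quad(i>8).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi$ be the six-dimensional vector space defined by the two linear equations in (\ref{3.3}).
A point $\bfx$ of $V_\bfc$ is a singular zero of the cubic form on $\Pi$ precisely when
\begin{equation}\label{3.5}
x_i^2=\sigma c_i+\nu\qquad(1\le i\le 8)
\end{equation}
for some $(\sigma,\nu)\ne(0,0)$. Only finitely many projective points satisfy (\ref{3.5}) with
$\sigma=0$. Otherwise we may rescale $\bfx$ so that $\sigma=1$. Since $\sum x_i=0$, the number
$\nu$ is then a zero of the polynomial
$$\prod\bigl(\pm\sqrt{c_1+\nu}\pm\dots\pm\sqrt{c_8+\nu}\bigr),$$
the product being over all choices of signs. No factor vanishes identically, because analytic
continuation around $\nu=-c_1$ changes the sign of its first term only. There are thus finitely
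many choices for $\nu$, and hence for $\bfx$. So $V_\bfc$ is a cubic hypersurface in
$\dbP(\Pi)\cong\dbP^5$ with isolated singularities.

Let $\bfx$ be a singular point. By (\ref{3.5}) and the distinctness of the $c_i$, at most one
coordinate of $\bfx$ is zero. For $\bfxi\in\Pi$ one has
$$\sum_{i=1}^8(x_i+\xi_i)^3=3\sum_{i=1}^8x_i\xi_i^2+\sum_{i=1}^8\xi_i^3 .$$
The radical of the quadratic form $\sum x_i\xi_i^2$ on $\Pi$ consists of those $\bfxi\in\Pi$ for
which $(x_1\xi_1,\ldots,x_8\xi_8)$ lies in the span of $\bfc$ and $(1,\ldots,1)$. The map
$\bfxi\mapsto(x_1\xi_1,\ldots,x_8\xi_8)$ is injective on $\Pi$, since a vector in its kernel has
at most one non-zero coordinate and has coordinate sum zero. The radical therefore has dimension
at most $2$, and it contains $\bfx$. It follows that, in an affine chart, the Hessian at the
singular point has rank at least $4$. By the splitting lemma \cite[\S I.2.4]{GLS}, the singularity
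is analytically equivalent to
$$z_1^2+z_2^2+z_3^2+z_4^2+z_5^l=0$$
for some $l\ge 2$.

The eigenvalues of the monodromy of this singularity are the numbers $(-1)^4\zeta$, where
$\zeta^l=1$ and $\zeta\ne1$ (see \cite[Theorem 9.1]{Mil}). None of them is $1$, so the link is a
rational homology sphere (see \cite[\S8]{Mil}). Thus $V_\bfc(\dbC)$ is a compact oriented rational
homology manifold of real dimension $8$, and Poincar\'e duality gives $b_i=b_{8-i}$. The Lefschetz
hyperplane theorem, which is valid for singular hypersurfaces in $\dbP^5$, shows that $b_0=b_2=1$
and $b_1=b_3=0$. This proves (\ref{3.4}).
\end{proof}

\begin{proof}[The proof of Lemma \ref{lemma3.1}]
Let $U$ be the open subscheme of affine $8$-space over $\dbZ[1/6]$ on which
$\prod_{i<j}(c_i-c_j)$ is invertible. The equations (\ref{3.3}) define a proper morphism
$\pi:\mathcal V\to U$. The sheaves $R^i\pi_*\dbQ_2$ are constructible, and by proper base change
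their stalks are the \'etale cohomology groups of the geometric fibres (see
\cite[Chapter VI]{Mln}). The Betti numbers of these fibres are therefore bounded, and the set of
points of $U$ at which (\ref{3.4}) fails is constructible. By Lemma \ref{lemma3.2} and the
comparison theorem, this set contains no point of characteristic zero. By Chevalley's theorem, its
image in $\operatorname{Spec}\dbZ[1/6]$ is finite. Since $\lam_p(\bfc)\ll1$, we may ignore the
finitely many primes in this image.

For any other prime, the fibre $V_\bfc$ over $\overline{\dbF}_p$ is a cubic fourfold satisfying
(\ref{3.4}). The third and fourth powers of the hyperplane class are non-zero, and so they span
$H^6$ and $H^8$. Frobenius acts on these spaces by $p^3$ and $p^4$ respectively. By
\cite[Corollaire 3.3.4]{Del}, its eigenvalues on $H^i$ have modulus at most $p^{i/2}$. The trace
formula now gives
\begin{equation}\label{3.6}
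\#V_\bfc(\dbF_p)=p^4+p^3+O(p^2).
\end{equation}

Let $V\subseteq\dbP^7$ be defined by $\sum x_i^3=\sum x_i=0$, and let $\widehat V\subseteq\dbF_p^8$
be the set of solutions of these two equations. By orthogonality and (\ref{3.2}), one has
$\#\widehat V=p^6+O(p^4)$, whence
\begin{equation}\label{3.7}
\#V(\dbF_p)=p^5+p^4+O(p^3).
\end{equation}
The number $A(p,0,b+c_i)$ vanishes unless $b\equiv-c_i\pmod p$. Since the $c_i$ are distinct
modulo $p$, we may therefore include $a=0$ in the sum defining $\lam_p(\bfc)$. Orthogonality then
yields
$$p^3(p-1)\lam_p(\bfc)=\sum_{\bfx\in\widehat V}e(\bfc\cdot\bfx/p)
=1+p\,\#V_\bfc(\dbF_p)-\#V(\dbF_p).$$
In the last step we used that a point of $V(\dbF_p)$ contributes $p-1$ if it lies on $V_\bfc$, and
$-1$ otherwise. By (\ref{3.6}) and (\ref{3.7}), the right hand side is $O(p^3)$, as required.
\end{proof}

\section{The basic estimate}
We say that a positive number $\del$ is \emph{admissible} if, for each $X\ge1$, there is a set
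$\grE\subseteq[0,1)$ with
\begin{equation}\label{4.1}
\meas(\grE)\ll X^{-\del}\quad\text{and}\quad\int_{[0,1)\setminus\grE}J(\alp;X)\d\alp\ll X^4 .
\end{equation}
In this section we convert an imperfect bound for $I_8$ into an admissible exponent.

\begin{theorem}\label{theorem4.1}
Suppose that $0<\tet\le1/3$, and that $I_8(Y)\ll Y^{4+\tet+\eps}$ for $Y\ge1$. Then $\del$ is
admissible whenever
\begin{equation}\label{4.2}
0<\del<\frac{1-\tet}{5(1+\tet)} .
\end{equation}
\end{theorem}

We assume the hypotheses of Theorem \ref{theorem4.1} for the rest of the section. By (\ref{4.2}),
we may fix $\eta$ with
$$\frac{\tet}{1+\tet}<\eta<\frac{1-5\del}2 .$$
Put
$$Q=X^{(3+\del)/2},\quad H=X^\eta,\quad P=(Q/H)^{1/2},\quad L=Q/X,\quad Y=X/H .$$
Then $P^2H=LX$ and $P^2=LY$. Our choice of $\eta$ ensures that both of the quantities
\begin{equation}\label{4.3}
\frac{Y^\tet}H=X^{\tet-\eta(1+\tet)}\quad\text{and}\quad
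\frac{L^4}{HP^3}=X^{(5\del+2\eta-1)/4}
\end{equation}
are negative powers of $X$. Moreover, one has $H\le X^{1/2}$, $L=X^{(1+\del)/2}$,
$P/L=X^{(1-\del-2\eta)/4}\ge X^\del$ and $P^4/Y^3=HX^\del$. For large $X$, therefore,
\begin{equation}\label{4.4}
2H<L<P\quad\text{and}\quad Y^3\le P^4 .
\end{equation}

Let $\calP$ and $\calH$ be the sets of primes in $(P,2P]$ and $(H,2H]$ respectively. These sets
are disjoint. Define
$$\calM=\{p_1p_2:p_1,p_2\in\calP,\ p_1<p_2\}\quad\text{and}\quad
\calQ=\{mp:m\in\calM,\ p\in\calH\}.$$
For $q\in\calM\cup\calQ$, put
$$v(q)=\frac1{\varphi(q)}\sideset{}{^*}\sum_{a\bmod q}(L/q)^4
\int_0^1G(a/q,\bet;q/L)^8\d\bet .$$
The length $q/L$ of the Weyl sum lies in $(X,8X]$ when $q\in\calQ$, and in $(Y,4Y]$ when
$q\in\calM$. The point of this normalisation is that the dual sums have the same length in both
cases.

Let $\calC$ be the set of $\bfc\in\dbZ^8$ with distinct coordinates, all satisfying
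$|c_i|\le L/4$. Define
$$\mu(\bfc)=L^{-4}\int_0^1\prod_{i=1}^8\psi\Bigl(\frac{c_i-\gam}L\Bigr)\d\gam
\quad\text{and}\quad u(q)=\sum_{\bfc\in\calC}\mu(\bfc)\lam_q(\bfc).$$
The weights $\mu(\bfc)$ do not depend on $q$, and they satisfy
\begin{equation}\label{4.5}
\mu(\bfc)\ge0\quad\text{and}\quad\sum_{\bfc\in\calC}\mu(\bfc)\ll L^4 .
\end{equation}

\begin{lemma}\label{lemma4.2}
For $q\in\calM\cup\calQ$, one has $|u(q)-v(q)|\le\frac12v(q)+O(1)$.
\end{lemma}

\begin{proof}
Let $(a,q)=1$, and write $\bet=(b+\gam)/q$ with $b\in\{0,\ldots,q-1\}$ and $0\le\gam<1$. We insert
the expansion
$$e\bigl((ax^3+bx)/q\bigr)=q^{-1/2}\sum_{c\bmod q}A(q,a,b+c)e(-cx/q)$$
into the definition of $G$, and apply Poisson summation in $x$. This gives
$$G(a/q,\bet;q/L)=(q/L)^{1/2}\sum_{c\in\dbZ}z_c,$$
where
$$z_c=L^{-1/2}\psi\Bigl(\frac{c-\gam}L\Bigr)A(q,a,b+c).$$
The numbers $z_c$ are real, and vanish for $|c|>L/4$. Put
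$$s_j=\sum_{c\in\dbZ}z_c^j\quad\text{and}\quad E=\sum_{\bfc\in\calC}z_{c_1}\cdots z_{c_8}.$$
Then $v(q)$ and $u(q)$ are the mean values, over $a$, $b$ and $\gam$, of $s_1^8$ and $E$
respectively.

Since $q$ has at most three prime factors, it follows from (\ref{3.2}) that $z_c\ll L^{-1/2}$.
Hence $s_j\ll1$ for $2\le j\le8$. Now $E$ is $8!$ times the eighth elementary symmetric function
of the $z_c$. By Newton's identities, $E-s_1^8$ is a fixed polynomial in $s_1,\ldots,s_8$ having
degree $6$ in $s_1$. Thus $E-s_1^8\ll1+s_1^6$, and so $|E-s_1^8|\le\frac12s_1^8+O(1)$. The lemma
follows on averaging.
\end{proof}

For denominators with two prime factors, we use the assumed bound for $I_8$.

\begin{lemma}\label{lemma4.3}
One has
$$\frac1{\#\calM}\sum_{m\in\calM}v(m)\ll X^\eps Y^\tet .$$
\end{lemma}

\begin{proof}
Put $N=(4Y)^{1+\eps}$. For $m\in\calM$, parts (c) and (a) of Lemma \ref{lemma2.1} give
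$$\int_0^1G(a/m,\bet;m/L)^8\d\bet\ll J(a/m;N)\ll N^3\int_{\|\alp-a/m\|\le N^{-3}}J(\alp;N)\d\alp .$$
The reduced fractions $a/m$ with $m\in\calM$ are spaced at least $(16P^4)^{-1}$ apart modulo $1$.
Each $\alp$ therefore lies in $O(1+P^4N^{-3})$ of the arcs of integration. By (\ref{4.4}) and our
hypothesis on $I_8$, we deduce that
$$\sum_{m\in\calM}\varphi(m)v(m)\ll Y^{-4}(N^3+P^4)I_8(N)\ll X^{O(\eps)}P^4Y^\tet .$$
Since $\varphi(m)\gg P^2$ and $\#\calM\gg P^2(\log X)^{-2}$, the conclusion follows.
\end{proof}

We now come to the main step, in which the third prime removes the loss $Y^\tet$.

\begin{lemma}\label{lemma4.4}
One has
$$\frac1{\#\calQ}\sum_{q\in\calQ}v(q)\ll1 .$$
\end{lemma}

\begin{proof}
For $\bfc\in\calC$, write
$$\Lambda(\bfc)=\frac1{\#\calH}\sum_{p\in\calH}\lam_p(\bfc)\quad\text{and}\quad
\Xi(\bfc)=\frac1{\#\calM}\sum_{m\in\calM}\lam_m(\bfc).$$
By (\ref{3.1}), we have
\begin{equation}\label{4.6}
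\frac1{\#\calQ}\sum_{q\in\calQ}u(q)=\sum_{\bfc\in\calC}\mu(\bfc)\Lambda(\bfc)\Xi(\bfc).
\end{equation}

The non-zero integer $\prod_{i<j}(c_i-c_j)$ has absolute value at most $L^{28}$, and so it is
divisible by only $O(1)$ primes of $\calH$. For these primes we use the bound $\lam_p(\bfc)\ll1$,
and for the others we use Lemma \ref{lemma3.1}. Thus
\begin{equation}\label{4.7}
\Lambda(\bfc)\ll H^{-1}\log X .
\end{equation}

Since $L<P$, Lemma \ref{lemma3.1} applies to every $p\in\calP$. Put $n=\#\calP$. The numbers
$\lam_p(\bfc)$ are real, so (\ref{3.1}) gives
$$n(n-1)\Xi(\bfc)=\Bigl(\sum_{p\in\calP}\lam_p(\bfc)\Bigr)^2-\sum_{p\in\calP}\lam_p(\bfc)^2
\ge-CnP^{-2}$$
for an absolute constant $C$. As $n\gg P/\log X$, it follows that
\begin{equation}\label{4.8}
|\Xi(\bfc)|\le\Xi(\bfc)+O(P^{-3}\log X).
\end{equation}
We sum (\ref{4.8}) against the weights $\mu(\bfc)$. By (\ref{4.5}), followed by Lemmata
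\ref{lemma4.2} and \ref{lemma4.3}, we obtain
\begin{align*}
\sum_{\bfc\in\calC}\mu(\bfc)|\Xi(\bfc)|
&\le\frac1{\#\calM}\sum_{m\in\calM}u(m)+O(L^4P^{-3}\log X)\\
&\ll X^\eps(Y^\tet+L^4P^{-3}).
\end{align*}
On combining this with (\ref{4.6}) and (\ref{4.7}), we find that
$$\frac1{\#\calQ}\sum_{q\in\calQ}u(q)\ll X^\eps\Bigl(\frac{Y^\tet}H+\frac{L^4}{HP^3}\Bigr).$$
By (\ref{4.3}), the right hand side is $O(1)$ when $\eps$ is small enough. Lemma \ref{lemma4.2}
shows that $v(q)\le2u(q)+O(1)$, and this completes the proof.
\end{proof}

It remains to show that the fractions with denominators in $\calQ$ cover most of the unit
interval. This is Jutila's argument \cite{Jut}, which is short enough to include.

\begin{proof}[The proof of Theorem \ref{theorem4.1}]
Let $\Phi=\sum_{q\in\calQ}\varphi(q)$. Since $\varphi(q)\asymp Q$ for $q\in\calQ$, we have
$\Phi\asymp Q\,\#\calQ\gg Q^2(\log X)^{-3}$. Let $r(\alp)$ be the number of reduced fractions
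$a/q\in[0,1)$ with $q\in\calQ$ and $\|\alp-a/q\|\le X^{-3}$. Define
$$w(\alp)=\frac{X^3r(\alp)}{2\Phi}\quad\text{and}\quad\grE=\{\alp\in[0,1):w(\alp)<\tfrac12\}.$$
The function $w$ has mean value $1$. For $h\ne0$, its $h$th Fourier coefficient is
$$\widehat w(h)=\frac{\sin(2\pi hX^{-3})}{2\pi hX^{-3}}\cdot\frac1\Phi\sum_{q\in\calQ}\
\sideset{}{^*}\sum_{a\bmod q}e(-ah/q).$$
The inner Ramanujan sum has absolute value at most $(q,h)$, and
$\sum_{q\le8Q}(q,h)\ll Q|h|^\eps$. By Parseval's identity, therefore,
$$\meas(\grE)\le4\int_0^1(w(\alp)-1)^2\d\alp\ll X^{3+\eps}Q^{-2}=X^{\eps-\del}.$$
On the other hand, parts (a) and (b) of Lemma \ref{lemma2.1} give
\begin{align*}
\int_{[0,1)\setminus\grE}J(\alp;X)\d\alp&\le2\int_0^1w(\alp)J(\alp;X)\d\alp\\
&\ll\frac1\Phi\sum_{q\in\calQ}\ \sideset{}{^*}\sum_{a\bmod q}J(a/q;X)
\ll\frac{X^4}{\#\calQ}\sum_{q\in\calQ}v(q).
\end{align*}
By Lemma \ref{lemma4.4}, this is $O(X^4)$. Hence every positive number smaller than $\del$ is
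admissible. Since $\del$ was arbitrary subject to (\ref{4.2}), the theorem follows.
\end{proof}

\section{The contribution of the exceptional set}
For $Z>0$, write
$$\grB(Z)=\{\alp\in[0,1):J(\alp;X)>ZX^4\}\quad\text{and}\quad\rho(Z)=\meas(\grB(Z)).$$
If $J(\alp;X)$ is very large, then $J$ is still large at every translate of $\alp$ by a fraction
with small prime denominator. This observation allows us to extract information about $\grE$ from
(\ref{4.1}).

\begin{lemma}\label{lemma5.1}
If $\del$ is admissible, then uniformly for $Z\ge1$ one has
$$\rho(Z)\ll Z^{-1}+X^{\eps-\del/3}Z^{-2/3}.$$
\end{lemma}

\begin{proof}
Put $W=X^\del$. It follows at once from (\ref{4.1}) that
\begin{equation}\label{5.1}
\rho(Z)\ll Z^{-1}+W^{-1}.
\end{equation}
This suffices when $Z\le10^5W$. Also, the set $\grB(Z)$ is empty when $Z\ge X^4$. We may therefore
suppose that $10^5W<Z<X^4$, and further that $\rho(Z)\ge X^{-4}$. Put $M=\frac18(Z/W)^{1/3}$, so
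that $M>5$. Let $n$ be the number of primes in $(M,2M]$. Then $n\gg M/\log X$.

Let $p$ be one of these primes and let $a\in\dbZ$. Consider the operator on functions of $\bet$
that multiplies the $x$th Fourier coefficient by $e(-ax^3/p)$. It is an isometry of $L^2$. When
$p\mid a$ it is the identity. Otherwise it is a linear combination of $p$ translations, with
coefficients of modulus at most $2p^{-1/2}$, by (\ref{3.2}). In either case its norm on $L^\infty$
is at most $2p^{1/2}$. By the Riesz--Thorin theorem, its norm on $L^8$ is at most
$(2p^{1/2})^{3/4}$. Hence
$$J(\alp;X)\le64p^3J(\alp+a/p;X)\le(Z/W)J(\alp+a/p;X).$$
Let $\chi$ be the indicator function of $\grB(Z)$. We have just shown that the function
$$\Psi(\alp)=\sum_{M<p\le2M}\frac1p\sum_{a=1}^p\chi(\alp-a/p)$$
vanishes outside $\grB(W)$.

The mean value of $\Psi$ is $n\rho(Z)$. For $h\ne0$, one has
$$|\widehat\Psi(h)|=|\widehat\chi(h)|\,\#\{M<p\le2M:p\mid h\}\le|\widehat\chi(h)|\log|h| .$$
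As a function of $\alp$, the integral $J(\alp;X)$ is a trigonometric polynomial of degree at most
$4X^3$. Thus $\grB(Z)$ is a union of $O(X^3)$ intervals, and so $\widehat\chi(h)\ll X^3/|h|$. We
use this bound for $|h|>X^{11}$, and Parseval's identity for the remaining $h$. In this way we
obtain
$$\sum_{h\ne0}|\widehat\Psi(h)|^2\ll\rho(Z)(\log X)^2+X^{-4}\ll\rho(Z)(\log X)^2 .$$
Schwarz's inequality now gives
$$n^2\rho(Z)^2\le\rho(W)\int_0^1\Psi(\alp)^2\d\alp
=\rho(W)\bigl(n^2\rho(Z)^2+O(\rho(Z)(\log X)^2)\bigr).$$
By (\ref{5.1}) we have $\rho(W)\ll W^{-1}$, and in particular $\rho(W)\le\frac12$ for large $X$.
We conclude that
$$\rho(Z)\ll W^{-1}n^{-2}(\log X)^2\ll W^{-1/3}Z^{-2/3}(\log X)^4,$$
and the lemma follows.
\end{proof}

We next record what we need from \cite{Woo}. Let $\grM$ be the set of $\alp\in[0,1)$ satisfying
$|q\alp-a|\le X^{-2}$ for some coprime integers $a$ and $q$ with $1\le q\le X$, and put
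$\grm=[0,1)\setminus\grM$. Then Theorem 2.1 and Lemma 2.3 of \cite{Woo} state that
\begin{equation}\label{5.2}
\int_\grm\int_0^1|g(\alp,\bet;X)|^{12}\d\bet\d\alp\ll X^{7+\eps},\qquad
\int_\grM J(\alp;X)\d\alp\ll X^{4+\eps}.
\end{equation}
Write $K(\alp)=\int_0^1|g(\alp,\bet;X)|^4\d\bet$. By \cite[equation (2.4)]{Woo}, whenever
$q\in\dbN$, $(a,q)=1$ and $D=q+X^3|q\alp-a|$, one has
$$K(\alp)\ll X^{3+\eps}(D^{-1}+X^{-1}+DX^{-3}).$$
When $\alp\in\grm$, Dirichlet's theorem supplies $a$ and $q$ with $X<D\le2X^2$. On each arc of
$\grM$ we have $D\le2X$, so that $K(\alp)\ll X^{3+\eps}D^{-1}$, and this bound may be integrated
directly. Thus
\begin{equation}\label{5.3}
\sup_{\alp\in\grm}K(\alp)\ll X^{2+\eps}\quad\text{and}\quad\int_\grM K(\alp)\d\alp\ll X^{1+\eps}.
\end{equation}

The next lemma allows us to feed the conclusion of Theorem \ref{theorem4.1} back into its
hypothesis.

\begin{lemma}\label{lemma5.2}
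If $\del\le1$ is admissible, then $I_8(X)\ll X^{4+(1-\del)/4+\eps}$.
\end{lemma}

\begin{proof}
By Schwarz's inequality, one has
$J(\alp;X)^2\le K(\alp)\int_0^1|g(\alp,\bet;X)|^{12}\d\bet$. Hence (\ref{5.2}) and (\ref{5.3})
give $\int_\grm J(\alp;X)^2\d\alp\ll X^{9+\eps}$. Put $Z_0=X^{(3+\del)/4}$. On using the second
bound of (\ref{5.2}) as well, we see that
$$\int_{\grB(Z_0)}J(\alp;X)\d\alp\ll X^{4+\eps}+X^{5+\eps}Z_0^{-1}.$$
Meanwhile, by Lemma \ref{lemma5.1}, the complement of $\grB(Z_0)$ contributes at most
$$X^4\int_0^{Z_0}\rho(Z)\d Z\ll X^{4+\eps}\bigl(1+(Z_0X^{-\del})^{1/3}\bigr).$$
Both contributions are $O(X^{4+(1-\del)/4+\eps})$.
\end{proof}

\begin{proof}[The proof of Theorems \ref{theorem1.1}, \ref{theorem1.2} and \ref{theorem1.3}]
By (\ref{1.2}), we may apply Theorem \ref{theorem4.1} with $\tet=1/3$. Thus every positive
$\del<1/10$ is admissible. By Lemma \ref{lemma5.2}, we may now apply Theorem \ref{theorem4.1} with
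$\tet=9/40$, and so every positive $\del<31/245$ is admissible. Fix $\del$ with
$$1/8<\del<31/245,$$
and let $\grE$ satisfy (\ref{4.1}). Theorem \ref{theorem1.1} follows at once.

In Theorem \ref{theorem1.2}, the points with $\alp\notin\grE$ contribute $O(X^4)$. By (\ref{5.3}),
the remaining points of $\grL$ contribute at most
$$X^{17/8}\int_\grE K(\alp)\d\alp\ll X^{17/8+\eps}(X^{2-\del}+X).$$
This is also $O(X^4)$, since $\del>1/8$.

Finally, since $\del/3>1/24$, the estimate (\ref{1.3}) follows from Lemma \ref{lemma5.1}. As
$\rho(Z)\le1$ for all $Z$, and $\rho(Z)=0$ for $Z\ge X^4$, we deduce that
\begin{align*}
\int_0^1J(\alp;X)^{2/3}\d\alp&=\tfrac23X^{8/3}\int_0^{X^4}Z^{-1/3}\rho(Z)\d Z\\
&\ll X^{8/3}(1+X^{-1/24}\log X).
\end{align*}
This confirms (\ref{1.4}).
\end{proof}

\section{Pointwise estimates for Weyl sums}
Let $\calI\subseteq[1,X]$ be an interval, and put $F(\bet)=\sum_{x\in\calI}e(\xi x^3+\bet x)$. The
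trigonometric polynomial $F^4$ has at most $4X$ frequencies. By Cauchy's inequality and Parseval's
identity, therefore, one has $\sup|F|^8\le4X\int_0^1|F(\bet)|^8\d\bet$. It follows from Lemma
\ref{lemma2.1}(a) that
\begin{equation}\label{6.1}
\sup_{\bet\in\dbR}\Bigl|\sum_{x\in\calI}e(\xi x^3+\bet x)\Bigr|^8\ll XJ(\alp;X)
\qquad(|\xi-\alp|\le X^{-3}).
\end{equation}

\begin{proof}[The proof of Theorem \ref{theorem1.4}]
Fix $\eps>0$. For $j\in\dbN$, it follows from (\ref{1.3}) that the set of $\alp\in[0,1)$ with
$J(\alp;2^j)>j^{1+\eps}2^{4j}$ has measure $O(j^{-1-\eps}+2^{-j/24})$. By the Borel--Cantelli
lemma, almost every $\alp$ lies in only finitely many of these sets. When $2^{j-1}<X\le2^j$, Lemma
\ref{lemma2.1}(a) gives $J(\alp;X)\ll J(\alp;2^j)$. On letting $\eps$ run through a sequence
tending to zero, we obtain the first assertion. The second then follows from (\ref{6.1}).
\end{proof}

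\begin{proof}[The proof of Theorem \ref{theorem1.5}]
We may take $X$ to be an integer. For $0\le m<X^3$, put $\calI_m=[mX^{-3},(m+1)X^{-3})$ and
$$T_m=\max_{\calI\subseteq[1,X]}\ \sup_{\xi\in\calI_m}\ \sup_{\bet\in\dbR}
\Bigl|\sum_{x\in\calI}e(\xi x^3+\bet x)\Bigr|,$$
where $\calI$ runs over intervals. Let $N_m$ be the number of integers $h$ with
$1\le h\le\frac16k!\,(2X)^{k-3}$ for which the fractional part of $\alp h$ lies in $\calI_m$. We
use Lemmata 1 and 6 of Heath-Brown \cite{HB1}, in the form recorded in \cite[\S3]{Woo}. These
state that
\begin{equation}\label{6.2}
|f_k(\alp;X)|^{2^{k-3}}\ll X^{2^{k-3}-1}+X^{2^{k-3}-k+2+\eps}\sum_{0\le m<X^3}N_mT_m
\end{equation}
and that $N_m\ll\Theta X^{k-3}$.

By (\ref{6.1}), one has $T_m^8\ll XJ(\gam;X)$ for every $\gam\in\calI_m$. Hence (\ref{1.4}) gives
$$\sum_{0\le m<X^3}T_m^{16/3}\ll X^{11/3}\int_0^1J(\gam;X)^{2/3}\d\gam\ll X^{19/3}.$$
Since $\sum N_m\ll X^{k-3}$, an application of H\"older's inequality shows that
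\begin{align*}
\sum_mN_mT_m&\le\Bigl(\sum_mN_m\Bigr)^{13/16}\Bigl(\sum_mN_mT_m^{16/3}\Bigr)^{3/16}\\
&\ll X^{k-3}(\Theta X^{19/3})^{3/16}=X^{k-2}(X\Theta)^{3/16}.
\end{align*}
On substituting this into (\ref{6.2}), we obtain
$$f_k(\alp;X)\ll X^{1-2^{3-k}}+X^{1+\eps}(X\Theta)^{\frac32 2^{-k}}.$$
The second term dominates, because $X\Theta\ge X^{-2}$. This completes the proof.
\end{proof}

\end{document}
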